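\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[A deformation of Artin groups]{A deformation of Artin groups and the strong isomorphism conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
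We show that all Artin groups of finite real type, and many of complex and
affine types, satisfy $\gamma=1$, also after taking finite wreath products.
Hence they are $K$-amenable, and the isomorphism conjecture with coefficients
holds for their $\ell^1$, maximal and reduced completions. The proof deforms a
faithful linear representation to a finite one.
\end{abstract}
\maketitle

\section{Introduction}
We prove a strong form of the isomorphism conjecture for all Artin groups of
finite real type, and for large classes of other types. Our starting point is a
theorem of Roushon \cite[Theorem 1.1]{Rou}. It gives the Farrell--Jones
conjecture in $K$-, $L$- and $A$-theory, with coefficients and finite wreath
products, for the types $A_n$, $B_n$, $D_n$, $F_4$, $G_2$, $I_2(p)$,
$\tilde A_n$, $\tilde B_n$, $\tilde C_n$ and $G(de,e,r)$ with $d,r\geq2$. His
proof builds the groups from surface groups by successive fibrations. No such
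structure is known in the types $E_6$, $E_7$, $E_8$ and $H_4$. Nonpositive
curvature has since given the Farrell--Jones conjecture for all finite real and
FC types (\cite{HO}, \cite{CCGHO}) and for extra-large type (\cite{DMS}). We
extend Roushon's theorem in another direction, to the theories attached to
completions of the group ring, and we enlarge his list of groups.

For a countable group $G$ and a separable $G$-$C^*$-algebra $B$ there are
natural maps
\begin{equation}\label{maps}
K^{\rm top}_*(G;B)\to K_*(\ell^1(G,B))\to K_*(B\rtimes_{\max}G)\to K_*(B\rtimes_rG).
\end{equation}
The Bost conjecture says that the first is an isomorphism, and the
Baum--Connes conjecture says that the composite is. The condition $\gamma=1$
(Definition \ref{S}) says that assembly is already an isomorphism in the
category $KK^G$, before any functor is applied. It makes all three maps
isomorphisms. It does not follow from the Farrell--Jones and Baum--Connes
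conjectures. An infinite hyperbolic group with property (T) satisfies both of
them with coefficients (\cite{BLR}, \cite{Laf2}), and yet the last map in
\eqref{maps} is not injective for $B=\C$.

On the analytic side, the Baum--Connes conjecture with coefficients was proved
for pure braid groups in \cite{OO}, for braid groups in \cite{Sch}, and for
even Artin groups of FC type in \cite{BKW}. These proofs use extensions of free
groups. Without coefficients it holds when all labels are at least $5$
(\cite{Hae}). Its version with finite wreath products was introduced in
\cite{NP}.

Our main result is the following.

\begin{thm}\label{main}
Let $\Gamma$ be one of the following groups.
\begin{enumerate}
\item An Artin group of any finite real type.
\item The braid group of an irreducible finite complex reflection group other
than $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$ and $G_{34}$.
\item An Artin group such that every connected full subdiagram of its Coxeter
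diagram with no label $\infty$ is of finite type or of type $\tilde A_n$,
$\tilde B_n$ or $\tilde C_n$. This includes all Artin groups of FC type.
\end{enumerate}
Then, for every finite group $F$, every subgroup of $\Gamma\wr F$ satisfies
$\gamma=1$.
\end{thm}

\begin{proof}
Definition \ref{S} introduces a class $\cS$ of groups whose finite wreath
products satisfy $\gamma=1$. The groups above lie in $\cS$ by Theorems
\ref{real} and \ref{others}. The condition $\gamma=1$ passes to subgroups by
(K1) in Section 3.
\end{proof}

The list contains all the groups of \cite[Theorem 1.1]{Rou}. The main new
cases are $E_6$, $E_7$, $E_8$, $H_4$ and $G_{31}$. For these we know of no
earlier proof of $\gamma=1$, of $K$-amenability, or of the Bost conjecture.

\begin{cor}\label{cor}
Let $G$ be a subgroup of $\Gamma\wr F$, with $\Gamma$ and $F$ as in Theorem
\ref{main}. For every separable $G$-$C^*$-algebra $B$, the three maps in
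\eqref{maps} are isomorphisms, and $B\rtimes_{\max}G\to B\rtimes_rG$ is a
$KK$-equivalence. In particular $G$ is $K$-amenable.
\end{cor}

In place of fibrations we use a deformation. An Artin group of finite real
type has a faithful representation depending on two parameters, and for one
value of the parameters the image is finite. So Kasparov's $\gamma$-element of
$GL_N(\C)$ pulls back to $1$ for every value. A single value need not give a
discrete embedding, and we therefore use infinitely many values together. We
show that the group acts amenably on the resulting infinite product of flag
varieties, and then apply a theorem of Tu. The argument works for a general
class of linear groups (Theorem \ref{linear}).

Three ideas from earlier work enter here. Guentner, Higson and Weinberger
\cite{GHW} studied linear groups through many absolute values at once. Higson
\cite{Hig} used amenable actions on spaces of measures. Gong, Wu and Yu
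\cite{GWY} deformed an action to the trivial one. All three used these ideas to
prove injectivity of assembly maps.

One would like to have Theorem \ref{main} for every Artin group, and we do not
prove this. The missing cases are described at the end of the paper.

Section 2 collects facts on Artin groups, and Section 3 states the results.
The amenability statement is proved in Section 4. The theorems on $\cS$ and
Corollary \ref{cor} are proved in Section 5. In Section 6 we compute the
$K$-theory of the $C^*$-algebras of pure Artin groups.

\section{Artin groups}
Let $(m_{st})$ be a Coxeter matrix on a finite set $I$. The Artin group $\cA_I$
is generated by $I$, with a relation $sts\cdots=tst\cdots$ of length $m_{st}$
on each side whenever $s\neq t$ and $m_{st}<\infty$. Adding the relations
$s^2=1$ gives the Coxeter group $\cW_I$. The kernel $\cP_I$ of
$\cA_I\to\cW_I$ is the pure Artin group. If $\cW_I$ is a finite or affine
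reflection group, then $\cP_I$ is the fundamental group of the complement of
the complexified reflecting hyperplanes (\cite{Bri}, \cite{vdL}). We call this
complement the pure space.

For $J\subset I$ the map $\cA_J\to\cA_I$ is injective (\cite{vdL}), and there
is a retraction of $\cP_I$ onto $\cP_J=\cP_I\cap\cA_J$
(\cite[Theorem 2.2]{GP}). If $m_{st}=\infty$, then $\cA_I$ is the amalgam of
$\cA_{I-s}$ and $\cA_{I-t}$ over $\cA_{I-\{s,t\}}$.

The pure braid group of a finite complex reflection group is again the
fundamental group of the complement of the reflecting hyperplanes. It has
finite index in the braid group, which is the fundamental group of the orbit
space of the complement. We use the Shephard--Todd names for the irreducible
groups (see \cite{OT}).

The next theorem is due to Bigelow \cite{Big} and Krammer \cite{Kra} in type
$A$, and to Cohen--Wales \cite{CW} and Digne \cite{Dig} in general.

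\begin{thm}\label{LK}
An Artin group of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$ has a faithful
representation in $GL_N(\Z[r^{\pm1},t^{\pm1}])$ whose specialization at
$r=t=1$ consists of permutation matrices.
\end{thm}

\begin{proof}
Take the faithful representation of \cite[Theorem 1.2]{CW}. It has a basis
$x_\beta$ indexed by the positive roots. The generator with simple root
$\alpha_k$ sends $x_\beta$ to $\tau_kx_\beta+tT_{k,\beta}x_{\alpha_k}$. Here
$\tau_kx_\beta$ equals
$$0,\qquad rx_{\beta-\alpha_k},\qquad x_\beta,\qquad (1-r^2)x_\beta+rx_{\beta+\alpha_k}$$
when $(\alpha_k,\beta)=2,1,0,-1$ respectively. By \cite[\S3]{CW} we have
$T_{k,\alpha_k}=r^4$, and $r^2-1$ divides $T_{k,\beta}$ for
$\beta\neq\alpha_k$. So at $r=t=1$ the generator fixes $x_{\alpha_k}$ and
permutes the other basis vectors.
\end{proof}

Every other irreducible Artin group of finite real type embeds in one of these
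(\cite{Cri}). For instance, type $H_4$ embeds in type $E_8$.

\section{Statements of results}
All groups called $G$, $H$ or $Q$ are countable and discrete, and all
$C^*$-algebras are separable. We regard $KK^G$ as a triangulated category, as
in \cite{MN}, and write Kasparov products as compositions. Let $\cL_G$ be the
smallest triangulated subcategory that is closed under countable direct sums
and contains all algebras $\Ind_H^GB$ with $H$ finite. Put
$G_{[n]}=G^n\rtimes S_n$. The wreath product $G\wr F$ is a subgroup of
$G_{[|F|]}$.

\begin{defn}\label{S}
The group $G$ satisfies $\gamma=1$ if $\C\in\cL_G$. Equivalently, the Dirac
morphism of \cite{MN} is invertible. Let $\cS$ be the class of groups $G$ such
that $G_{[n]}$ satisfies $\gamma=1$ for every $n\geq1$.
\end{defn}

Let $\Prob(G)\subset\ell^1(G)$ be the set of probability measures on $G$. An
action of $G$ on a compact space $Y$ is \emph{amenable} if there are continuous
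maps $\mu_m:Y\to\Prob(G)$ with $\sup_y\|s\mu_m(y)-\mu_m(sy)\|_1\to0$ for each
$s\in G$. We use four known results.

\medskip
\noindent{\bf (K1)} (\cite{MN}) The category $\cL_G$ is closed under retracts
and under tensor products with arbitrary $G$-$C^*$-algebras. So $\gamma=1$
implies $\cL_G=KK^G$. For a subgroup $H$ of $G$, restriction maps $\cL_G$ into
$\cL_H$, and induction maps $\cL_H$ into $\cL_G$.

\smallskip
\noindent{\bf (K2)} (\cite{HK}, \cite{Tu}; see \cite[\S8]{MN}) Every
a-T-menable group satisfies $\gamma=1$. If $G$ acts amenably on a compact
metrizable space $Y$, then $C(Y)\in\cL_G$.

\smallskip
\noindent{\bf (K3)} (\cite[\S2.4]{MN}) Let $B_1\subset B_2\subset\cdots$ be
invariant subalgebras with dense union in $B$. Suppose there are equivariant
completely positive contractions $B\to B_m$ converging pointwise to the
identity. Then $B$ is the homotopy colimit of the $B_m$ in $KK^G$. Hence
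$B\in\cL_G$ if all $B_m\in\cL_G$, and the map
$KK^G(B,\C)\to\varprojlim KK^G(B_m,\C)$ is onto.

\smallskip
\noindent{\bf (K4)} (\cite[\S5]{Kas}) Let $L=GL_N(\C)$ and $X=L/U(N)$. Let
$C_\tau(X)$ be the graded algebra of $C_0$-sections of the Clifford bundle of
$X$. There are classes $\beta\in KK^L(\C,C_\tau(X))$ and
$\alpha\in KK^L(C_\tau(X),\C)$ such that $\gamma_L=\alpha\circ\beta$ restricts
to $1$ on every compact subgroup of $L$.

\medskip
The class $\cS$ takes the place of the class $\mathcal C$ of \cite{Rou}. Its
closure properties follow by the usual arguments (compare \cite[\S10]{MN} and
\cite[Theorem 4.3]{NP}).

\begin{thm}\label{closure}
The class $\cS$ contains all a-T-menable groups. It is closed under passing to
subgroups, to overgroups of finite index, to extensions, and to unions of
increasing sequences.
\end{thm}

Let $R=\Z[t_1^{\pm1},\dots,t_d^{\pm1}]$ with $d\geq1$. For $z\in(\C^*)^d$, let
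$\rho_z:GL_N(R)\to GL_N(\C)$ be evaluation at $z$. The central result is the
following.

\begin{thm}\label{linear}
Let $G$ be a subgroup of $GL_N(R)$. If $\rho_z(G)$ is relatively compact in
$GL_N(\C)$ for some $z\in(\C^*)^d$, then $G\in\cS$.
\end{thm}

\begin{rem}
The hypothesis cannot be dropped, since $SL_3(\Z)$ has property (T). The
theorem applies to the whole kernel of $GL_N(R)\to GL_N(\Z)$, $t_i\mapsto1$,
although this kernel has higher rank for $N\geq3$.
\end{rem}

\begin{thm}\label{real}
Every Artin group of finite real type belongs to $\cS$.
\end{thm}

\begin{thm}\label{others}
The groups in parts (2) and (3) of Theorem \ref{main} belong to $\cS$.
\end{thm}

Finally we have a computation. Its $K$-groups in type $A$ were found in
\cite{ABGRW}.

\begin{thm}\label{compute}
Let $\cP$ be the pure Artin group of a nontrivial finite Coxeter group $\cW$,
and put $k=|\cW|/2$. Then $C^*_{\max}(\cP)$ and $C^*_r(\cP)$ are both
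$KK$-equivalent to a direct sum of $k$ copies of $C(S^1)$. In particular their
groups $K_0$ and $K_1$ are free abelian of rank $k$.
\end{thm}

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
Type & $H_3$ & $F_4$ & $H_4$ & $E_6$ & $E_7$ & $E_8$\\
\hline
$k$ & $60$ & $576$ & $7200$ & $25920$ & $1451520$ & $348364800$\\
\hline
\end{tabular}

\smallskip
Table 1
\end{center}

\section{Linear groups and flag varieties}
Identify $X=L/U(N)$ with the set of Hermitian norms on $\C^N$, where
$(gx)(v)=x(g^{-1}v)$. Let $o$ be the standard norm $|\cdot|$. We give $X$ an
invariant measure and the invariant proper metric
$$\mathrm{dist}(x,y)=\max_{v\neq0}\Big|\log\frac{x(v)}{y(v)}\Big|.$$
Put $\ell(g)=\mathrm{dist}(o,go)=\log\max(\|g\|,\|g^{-1}\|)$. Let $\cF$ be the
variety of full flags in $\C^N$, and let $\xi_0$ be the standard flag.

The first lemma attaches a random norm to each flag. What matters is that the
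support grows only linearly in $r$.

\begin{lemma}\label{random}
For every $\varepsilon>0$ there is a number $M=M(\varepsilon)>1$, depending only
on $N$ and $\varepsilon$, with the following property. For every $r\geq1$ there
is a continuous map $\xi\mapsto f_\xi$ from $\cF$ to the probability densities
in $L^1(X)$ such that
\begin{enumerate}
\item $f_\xi$ is supported in the ball of radius $(M-1)r$ about $o$, and
\item $\|gf_\xi-f_{g\xi}\|_1\leq\varepsilon$ whenever $\ell(g)\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\mathbb R^N$, let $e^a$ be the diagonal matrix with entries
$e^{a_i}$. For $\xi=k\xi_0$ with $k\in U(N)$, put $x(\xi,a)=ke^{-a}o$. This does
not depend on $k$, and its distance from $o$ is $\max|a_i|$. Let $\varphi_x$ be
the normalized characteristic function of the unit ball about $x$. Then
$g\varphi_x=\varphi_{gx}$. By homogeneity and continuity of translation,
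$x\mapsto\varphi_x$ is uniformly continuous from $X$ to $L^1(X)$. For an
integer $n\geq4$, define
$$\Pi=\prod_{i=1}^N[2inr,(2i+1)nr],\qquad
f_\xi=\frac1{|\Pi|}\int_\Pi\varphi_{x(\xi,a)}\,da .$$
This is continuous in $\xi$, and (1) holds with $M=(2N+1)n+2$.

Suppose $\ell(g)\leq r$. Write $gk=k'ue^c$, with $k'$ unitary, $u$ unipotent
upper triangular and $c\in\mathbb R^N$. Then $k'\xi_0=g\xi$. Since
$\ell(ue^c)\leq r$, we have $|c_i|\leq r$ and $|u_{ij}|\leq e^{2r}$. Moreover
$$\mathrm{dist}\big(g\,x(\xi,a),\,x(g\xi,a-c)\big)=\ell(e^{a-c}ue^{c-a}).$$
For $a\in\Pi$ and $i<j$ we have $a_j-a_i\geq nr$. So the unipotent matrix on
the right has off-diagonal entries of size at most $e^{(4-n)r}\leq e^{4-n}$.
Hence $gf_\xi$ is within $\omega_n$ of
$|\Pi|^{-1}\int_{\Pi-c}\varphi_{x(g\xi,a)}\,da$, where $\omega_n$ depends only
on $N$ and $n$ and tends to $0$ as $n\to\infty$. This integral is within
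$|\Pi\,\triangle\,(\Pi-c)|/|\Pi|\leq2N/n$ of $f_{g\xi}$. Choose $n$ with
$\omega_n+2N/n\leq\varepsilon$.
\end{proof}

Next we choose the parameter values. Fix positive reals $w_1,\dots,w_d$ that
are linearly independent over $\mathbb Q$. Give the monomial
$t_1^{m_1}\cdots t_d^{m_d}$ the degree $\sum w_i|m_i|$. The degree of a Laurent
polynomial, vector or matrix is the largest degree of a monomial occurring in
it, with $\deg0=0$. Then $\deg(sv)\leq\deg s+\deg v$, and only finitely many
monomials have degree below a given bound. For each integer $T\geq2$ put
$$Z_T=\{(T^{\pm w_1},\dots,T^{\pm w_d})\},\qquad Z=\bigcup_{T\geq2}Z_T .$$
The sets $Z_T$ are disjoint, and each has $2^d$ points. For a fixed choice of
signs, distinct monomials take values that grow with distinct powers of $T$.
So for every nonzero vector $v$ of complex Laurent polynomials,
\begin{equation}\label{deg}
\lim_{T\to\infty}\ \max_{z\in Z_T}\ \frac{\log|v(z)|}{\log T}=\deg v .
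\end{equation}

Let $Y$ be the compact metrizable $L$-space of probability measures on $\cF$.
A subgroup $G$ of $GL_N(R)$ acts on $X^J$, $\cF^J$ and $Y^J$ for each
$J\subset Z$, through $\rho_z$ in the coordinate $z$.

\begin{prop}\label{amenable}
Let $G$ be a subgroup of $GL_N(R)$, let $S\subset G$ be finite, and let
$\varepsilon>0$. There are a finite set $J\subset Z$ and a continuous map
$\mu:Y^J\to\Prob(G)$, with all values supported in one finite set, such that
$$\|s\mu(y)-\mu(sy)\|_1\leq\varepsilon\qquad(s\in S,\ y\in Y^J).$$
\end{prop}

\begin{proof}
We attach a finite subset of $R^N$ to a tuple of norms. The norms at very large
parameter values will bound the degrees, and the others will bound the
coefficients. We may assume $S=S^{-1}$.

\medskip
\noindent{\bf Choice of constants.} The order of the choices matters. Fix
$c\geq1$ with $c>\deg s$ for all $s\in S$. Put
$$M_1=M(\varepsilon/2^{d+1}),\qquad D=2M_1c .$$
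By \eqref{deg}, no nonzero Laurent polynomial vanishes on all of $Z$. So there
is a finite set $Z'\subset Z$ such that evaluation on $Z'$ is injective on the
finite-dimensional space of complex Laurent polynomials of degree at most
$D+c$. Put $M_2=M(\varepsilon/(2|Z'|))$. Choose $r_2\geq1$ with
$\ell(\rho_z(s))\leq r_2$ for all $s\in S$ and $z\in Z'$. The set
$$E=\{v\in R^N:\ \deg v\leq D+c,\ \ |v(z)|\leq e^{2M_2r_2}\text{ for all }z\in Z'\}$$
is finite, because the coefficients of its elements are bounded integers.

Only now do we choose $T\geq3$. We take it so large that
$Z_T\cap Z'=\emptyset$ and the following hold.
\begin{itemize}
\item[(a)] $\ell(\rho_z(s))\leq c\log T$ for all $s\in S$ and $z\in Z_T$.
\item[(b)] If $v\in E$ and $|v(z)|\leq T^D$ for all $z\in Z_T$, then
$\deg v\leq D$.
\end{itemize}
Condition (a) is possible because $c>\deg s$. Condition (b) is possible by
\eqref{deg}, because $E$ is finite and does not depend on $T$.

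Put $J=Z_T\cup Z'$. Let $(M_z,r_z)=(M_1,c\log T)$ for $z\in Z_T$, and let
$(M_z,r_z)=(M_2,r_2)$ for $z\in Z'$. Put $\lambda_z=e^{M_zr_z}$. Note that
$\lambda_z^2=T^D$ for $z\in Z_T$.

\medskip
\noindent{\bf From norms to finite sets.} Let $\cB$ be the set of
$\bx=(x_z)\in X^J$ with $\mathrm{dist}(o,x_z)\leq\log\lambda_z$ for all $z$.
For $\bx\in\cB$, define
$$\Lambda(\bx)=\{v\in R^N:\ \deg v\leq D,\ \ x_z(v(z))\leq\lambda_z\text{ for all }z\in J\}.$$
This set contains the standard basis. It lies in $E$, since its elements
satisfy $|v(z)|\leq\lambda_z^2$. So $\Lambda$ is a Borel map with finitely many
values. We claim that
\begin{equation}\label{equiv}
s\Lambda(\bx)=\Lambda(s\bx)\qquad\text{if }s\in S\text{ and }\bx,\ s\bx\in\cB .
\end{equation}
Let $v\in\Lambda(\bx)$. Then
$(s\bx)_z((sv)(z))=x_z(v(z))\leq\lambda_z$ for all $z\in J$. As $s\bx\in\cB$,
this gives $|(sv)(z)|\leq\lambda_z^2$. Also $\deg(sv)\leq D+c$. The bounds on
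$Z'$ now show that $sv\in E$. The bounds on $Z_T$ and (b) then show that
$\deg(sv)\leq D$. Thus $s\Lambda(\bx)\subset\Lambda(s\bx)$. Applying this to
$s^{-1}$ and $s\bx$ proves \eqref{equiv}.

The group $G$ acts on the finite generating subsets of the module $R^N$, and
the stabilizers are finite. Choose a representative of each orbit, send it to
the uniform measure on its stabilizer, and extend equivariantly. This gives an
equivariant map $\kappa$ from finite generating subsets to finitely supported
elements of $\Prob(G)$.

\medskip
\noindent{\bf Averaging.} For $\xi\in\cF^J$, let $f_\xi$ be the product density
on $X^J$ whose factor at $z$ is given by Lemma \ref{random}, applied to $\xi_z$
and $r_z$. We use the tolerance $\varepsilon/2^{d+1}$ for $z\in Z_T$ and
$\varepsilon/(2|Z'|)$ for $z\in Z'$. For $s\in S$, both $f_\xi$ and $sf_\xi$ are
supported in $\cB$. Adding the errors of the factors gives
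$\|sf_\xi-f_{s\xi}\|_1\leq\varepsilon$. Define
$$\zeta(\xi)=\int_{\cB}\kappa(\Lambda(\bx))\,f_\xi(\bx)\,d\bx\in\Prob(G).$$
The map $\zeta$ is continuous, and its values are supported in one finite set.
By \eqref{equiv}, $s\zeta(\xi)$ is the same integral with $sf_\xi$ in place of
$f_\xi$. Hence $\|s\zeta(\xi)-\zeta(s\xi)\|_1\leq\varepsilon$. Finally, for
$y=(y_z)\in Y^J$, let $\mu(y)$ be the integral of $\zeta$ against the product
measure $\bigotimes_zy_z$. This is continuous in $y$ and satisfies the same
estimate.
\end{proof}

\section{Proofs of Theorems \ref{closure}--\ref{others}}
We write $\K$ for the compact operators on $\ell^2(G)$, with matrix units
$e_{g,g'}$ and the action $s\cdot e_{g,g'}=e_{sg,sg'}$. The algebra $B\otimes\K$
is naturally isomorphic to $B$ in $KK^G$.

\begin{proof}[Proof of Theorem \ref{closure}]
If $G$ is a-T-menable, then so is $G_{[n]}$, and (K2) applies. Subgroups are
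covered by (K1). The inclusion $(H_{[k]})_{[n]}\subset H_{[kn]}$ shows that
$H\in\cS$ implies $H_{[k]}\in\cS$. The group $H_{[k]}$ contains $H^k$, and it
contains a copy of every group in which $H$ has index $k$.

Let $1\to H\to G\to Q\to1$ be exact, with $H,Q\in\cS$. The induced surjection
$p:G_{[n]}\to Q_{[n]}$ has kernel $H^n$. For a finite subgroup $F$ of
$Q_{[n]}$, the group $p^{-1}(F)$ contains $H^n$ with finite index, so it
satisfies $\gamma=1$. The pullback along $p$ of an algebra induced from $F$ is
induced from $p^{-1}(F)$. By (K1) it lies in $\cL_{G_{[n]}}$. Pullback is
triangulated and preserves direct sums, so $\C=p^*\C\in\cL_{G_{[n]}}$.

For unions it is enough to show that $G=\bigcup G_m$ satisfies $\gamma=1$ when
each $G_m$ does. Let $B_m\subset\K$ consist of the operators that are block
diagonal for the partition of $G$ into cosets $gG_m$. It is induced from $G_m$,
so $B_m\in\cL_G$. Compression to the blocks gives equivariant conditional
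expectations $\K\to B_m$ converging pointwise to the identity. By (K3),
$\C\cong\K\in\cL_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
The group $G_{[n]}$ embeds in $GL_{nN}(R)$ by block monomial matrices, and it
satisfies the same hypothesis. So it is enough to show that $G$ satisfies
$\gamma=1$.

\medskip
\noindent{\bf Step 1: $\rho_z^*\gamma_L=1$ in $KK^G(\C,\C)$ for every $z$.}
Represent $\gamma_L$ by a unitary representation $\pi$ of $L$ on a graded
Hilbert space $\mathcal H$ and an operator $\Theta$. By the definition of
$KK^L$, the map $g\mapsto\pi(g)\Theta\pi(g)^*-\Theta$ is norm continuous with
compact values. Let $z(\tau)$, $0\leq\tau\leq1$, be a path in $(\C^*)^d$. Let
$G$ act on $C([0,1],\mathcal H)$ through $\pi\circ\rho_{z(\tau)}$ at the point
$\tau$. With the constant operator $\Theta$, this is a homotopy from
$\rho_{z(0)}^*\gamma_L$ to $\rho_{z(1)}^*\gamma_L$. As $(\C^*)^d$ is path
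connected, $\rho_z^*\gamma_L$ does not depend on $z$. For one value of $z$ the
map $\rho_z$ factors through a compact subgroup, and there the class is $1$ by
(K4).

\medskip
\noindent{\bf Step 2: each factor of $Y^Z$ splits off $\C$.}
The $U(N)$-invariant probability measure on $\cF$ is a point of $Y$ fixed by
$U(N)$. It defines a continuous $L$-map $j:X\to Y$. This gives an equivariant
homomorphism
$$\nu:C(Y)\otimes C_\tau(X)\to C_\tau(X),\qquad f\otimes\omega\mapsto(f\circ j)\,\omega .$$
Put $\delta=\alpha\circ\nu\circ(1\otimes\beta)\in KK^L(C(Y),\C)$. Its
restriction to the constants $\C\subset C(Y)$ is $\alpha\circ\beta=\gamma_L$.
By Step 1, the class $\delta_z=\rho_z^*\delta$ restricts to $1$ on $\C$.

\medskip
\noindent{\bf Step 3: so does the infinite product.}
By Proposition \ref{amenable}, there are finite sets
$J_1\subset J_2\subset\cdots$ with union $Z$ and continuous maps
$\mu_m:Y^{J_m}\to\Prob(G)$, each with values supported in one finite set, such
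that
\begin{equation}\label{asym}
\sup_y\|s\mu_m(y)-\mu_m(sy)\|_1\to0\qquad(s\in G).
\end{equation}
Put $B_m=C(Y^{J_m})$ and $B=C(Y^Z)$. Let $\Delta_m\in KK^G(B_m,\C)$ be the
exterior product of the $\delta_z$ with $z\in J_m$. By Step 2, $\Delta_{m+1}$
restricts to $\Delta_m$ on $B_m$, and $\Delta_m$ restricts to $1$ on $\C$. To
pass to the limit, we check the hypothesis of (K3) for the subalgebras
$B_m\otimes\K$ of $B\otimes\K$.

Fix $m$. Let $\phi:B\to B_m$ evaluate the coordinates outside $J_m$ at a chosen
point of $Y$. For $h\in G$ put $\phi^h=h\circ\phi\circ h^{-1}$. Each $\phi^h$ is
the identity on $B_m$. Define $\chi_{h,g}\in B_m$ and a multiplier $\chi_h$ of
$B_m\otimes\K$ by
$$\chi_{h,g}(y)=\big(\mu_m(g^{-1}y)(g^{-1}h)\big)^{1/2},\qquad
\chi_h=\sum_{g\in G}\chi_{h,g}\otimes e_{g,g}.$$
For fixed $g$, only finitely many $\chi_{h,g}$ are nonzero, and
$\sum_h\chi_{h,g}^2=1$. Also $s\cdot\chi_h=\chi_{sh}$. Therefore
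$$\Phi_m(b)=\sum_{h\in G}\chi_h\,(\phi^h\otimes\mathrm{id})(b)\,\chi_h$$
defines an equivariant completely positive contraction
$B\otimes\K\to B_m\otimes\K$. For $f\in B_m$ we have
$$\Phi_m(f\otimes e_{g,g'})=\theta f\otimes e_{g,g'},\qquad
\theta=\sum_h\chi_{h,g}\chi_{h,g'} .$$
Here $\theta(y)$ is the inner product of the square roots of the probability
measures $g\mu_m(g^{-1}y)$ and $g'\mu_m(g'^{-1}y)$. So
$$0\leq1-\theta(y)\leq\tfrac12\|g\mu_m(g^{-1}y)-g'\mu_m(g'^{-1}y)\|_1 .$$
By \eqref{asym}, the right side tends to $0$ uniformly in $y$ as $m\to\infty$.
Thus the contractions $\Phi_m$ converge to the identity on a dense subspace,
and hence everywhere. By (K3) there is a class $\Delta\in KK^G(B,\C)$
restricting to every $\Delta_m$. In particular it restricts to $1$ on $\C$.

\medskip
\noindent{\bf Step 4: conclusion.}
By Step 3, $\C$ is a retract of $C(Y^Z)$ in $KK^G$. By \eqref{asym}, $G$ acts
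amenably on the compact metrizable space $Y^Z$. So $C(Y^Z)\in\cL_G$ by (K2),
and $\C\in\cL_G$ by (K1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
The types $A_n$, $D_n$, $E_6$, $E_7$ and $E_8$ follow from Theorems \ref{LK}
and \ref{linear}. The other irreducible types are subgroups of these, and the
reducible types are direct products of irreducible ones. Apply Theorem
\ref{closure}.
\end{proof}

For the remaining groups we need a fibration of Brieskorn \cite{Bri} and
Nakamura \cite{Nak}. Put
$$\Omega_n=\{z\in(\C^*)^n:\ z_i\neq z_j\text{ for }i\neq j\}.$$
This is the pure space of type $A_n$. It is aspherical, and
$\pi_1(\Omega_n)\in\cS$.

\begin{lemma}\label{fibration}
For $e\geq2$, let $U$ be the set of $(y_0,\dots,y_n)\in\C^{n+1}$ with
$y_i^e\neq y_j^e$ for $i\neq j$. Let $U^*\subset U$ be the subset where
$y_0\neq0$. Then $\pi_1(U)$ and $\pi_1(U^*)$ belong to $\cS$.
\end{lemma}

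\begin{proof}
Map $U$ to $\Omega_n$ by $z_i=y_0^e-y_i^e$. The fibre over $z$ is a connected
$(\Z/e)^n$-cover of the $y_0$-line, branched at the $e$-th roots of the $z_i$.
These $en$ points are distinct and nonzero. So $U$ and $U^*$ are fibre bundles
over $\Omega_n$, with connected noncompact surfaces as fibres. Each fundamental
group is therefore an extension of $\pi_1(\Omega_n)$ by a free group, and free
groups are a-T-menable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{others}]
We use Theorem \ref{closure} throughout. Coxeter groups are a-T-menable
(\cite{BJS}). So in every case it is enough to treat the pure group.

\medskip
\noindent{\bf Complex types.} For $G(de,e,r)$ with $d\geq2$, raising each
coordinate to the power $de$ makes the pure space a covering of $\Omega_r$. For
$G(e,e,r)$ with $e\geq2$, the pure space is the space $U$ of Lemma
\ref{fibration}. In rank two the pure space is the product of $\C^*$ and a
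punctured sphere, which covers $G_4,\dots,G_{22}$. The symmetric groups and
$G_{23}$, $G_{28}$, $G_{30}$, $G_{35}$, $G_{36}$, $G_{37}$ are real. The braid
groups of $G_{25}$, $G_{26}$ and $G_{32}$ are the Artin groups of types $A_3$,
$B_3$ and $A_4$ (\cite{OS}). The braid group of $G_{31}$ is the centralizer of
an element in the Artin group of type $E_8$ (\cite[Theorem 12.4]{Bes}). This
exhausts part (2).

\medskip
\noindent{\bf Affine types.} Put $u_j=\exp(2\pi\sqrt{-1}\,x_j)$. Up to a factor
$\C$, the pure space of type $\tilde A_{n-1}$ is given in $\C^n$ by
$x_i-x_j\notin\Z$. The map $x\mapsto u$ makes it a covering of $\Omega_n$.

The pure space of type $\tilde B_n$ is given by $x_i\pm x_j\notin\Z$ for
$i\neq j$, and $x_j\notin\Z$. As in \cite{CMS}, put $y_j=(1+u_j)/(1-u_j)$. The
map $x\mapsto y$ is a covering onto
$$\{y\in\C^n:\ y_j^2\neq1,\ \ y_i^2\neq y_j^2\text{ for }i\neq j\}.$$
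The product of this space with $\C^*$ is $U^*$ for $e=2$, so Lemma
\ref{fibration} applies. In type $\tilde C_n$ we also require $2x_j\notin\Z$,
which adds the conditions $y_j\neq0$. The product with $\C^*$ is then the pure
space of type $B_{n+1}$.

\medskip
\noindent{\bf The general case of part (3).} We use induction on $|I|$. If no
label is $\infty$, then $\cA_I$ is a direct product of groups already treated.
Otherwise choose $s,t$ with $m_{st}=\infty$, and let $\cP_I$ act on the
Bass--Serre tree of the corresponding amalgam. The stabilizer $\cP_v$ of a
vertex $v$ is conjugate in $\cA_I$ to $\cP_{I-s}$ or $\cP_{I-t}$. It lies in
$\cS$ by induction, and there is a retraction $\cP_I\to\cP_v$.

Let $H$ be a finitely generated subgroup of $\cP_I$. It preserves a subtree
with finitely many orbits of vertices, represented by $v_1,\dots,v_k$. The
retractions give a homomorphism $H\to\prod_i\cP_{v_i}$ that is injective on the
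stabilizer of each $v_i$. Its kernel acts freely on the subtree, so it is a
free group. Hence $H\in\cS$. Finally, $\cP_I$ is the union of an increasing
sequence of such subgroups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
As functors of $B$, the four terms of \eqref{maps} are homological functors on
$KK^G$ that commute with countable direct sums. The maps between them are
natural, and they are isomorphisms when $B$ is induced from a finite subgroup.
See \cite[\S\S4--5]{MN}, and for the $\ell^1$-term see \cite[\S1]{Laf} and
\cite{Par}. By the five lemma they are isomorphisms on $\cL_G$, which is all of
$KK^G$. The same argument applies to the two crossed products, viewed as
triangulated functors from $KK^G$ to $KK$.
\end{proof}

\section{Computation of the $K$-groups}

\begin{proof}[Proof of Theorem \ref{compute}]
The pure space $V$ of $\cW$ is aspherical (\cite{Del}) and has the homotopy
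type of a finite complex. So $\cP$ is torsion free. By Corollary \ref{cor}, its
two $C^*$-algebras are $KK$-equivalent, and their $K$-theory is the
$K$-homology of $V$.

The integral homology of $V$ is free, with Poincar\'e polynomial
$\prod_i(1+m_it)$, where the $m_i$ are the exponents of $\cW$ (\cite{Bri},
\cite{OT}). The differentials of the Atiyah--Hirzebruch spectral sequence have
torsion image, so they vanish. The polynomial takes the value $|\cW|$ at $t=1$.
It takes the value $0$ at $t=-1$, since one exponent is $1$. Hence
$K_0(V)\cong K_1(V)\cong\Z^k$.

Since $\cP$ is torsion free and satisfies $\gamma=1$, the algebra $C^*_r(\cP)$
satisfies the universal coefficient theorem (\cite[\S9]{MN}). Its $KK$-type is
therefore determined by its $K$-groups.
\end{proof}

\begin{rem}
All the Betti numbers of $V$ enter this computation. We have not used
\cite[Lemma 6.1]{Rou}, which states that the suspension of $V$ is a wedge of
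$2$-spheres. That statement fails as soon as $H_2(V)\neq0$, for instance in
type $A_2$. The formula for the surgery groups deduced from it there needs the
higher Betti numbers as well.
\end{rem}

Theorem \ref{main} is complete for the finite real types only. We have not
treated the affine types $\tilde D_n$, $\tilde E_n$, $\tilde F_4$ and
$\tilde G_2$, the five complex groups excluded in part (2), or general Artin
groups. Nor do we decide whether the types $E_n$ and $H_4$ lie in Roushon's
class $\mathcal C$.

\medskip
\noindent{\bf Problem.} Show that every Artin group and every complex braid
group belongs to $\cS$. By the last step in the proof of Theorem \ref{others},
it is enough to consider irreducible Artin groups with no label $\infty$. By
Theorems \ref{closure} and \ref{linear}, it would suffice to find, for each
finitely generated subgroup of the pure group, a representation over some $R$
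with one relatively compact specialization and with kernel in $\cS$.

\end{document}
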